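\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{example}{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\kg}{\mathfrak{g}}
\newcommand{\km}{\mathfrak{m}}
\newcommand{\kf}{\mathfrak{f}}
\newcommand{\kn}{\mathfrak{n}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sch}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

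\title{The central limit theorem on nilpotent Lie groups\\ holds at bounded distance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that an i.i.d.\ random walk on a simply connected nilpotent Lie group, centered or not, can be coupled at time $N$ with a Brownian motion on the group so that the two lie at bounded distance with probability tending to one. No rescaling is involved. We identify the necessary and sufficient tail condition, which is weaker than a finite second moment. Under a third moment the coupling fails with probability $O(N^{-1/2})$, which is optimal. This strengthens the central limit theorem of B\'enard and Breuillard. We deduce the Berry--Esseen theorem for convex sets, with no regularity assumption on the increments, and we prove a converse to it. We also obtain convergence in total variation for spread-out walks and the local limit theorem for biased walks on lattices.
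\end{abstract}

\tableofcontents

\section{Introduction}

Let $X_1,X_2,\dots$ be independent random elements of a Lie group $G$ with a common law $\mu$. How close is the product $S_N=X_1\cdots X_N$ to the position $W_N$ of a Brownian motion on $G$?

For $G=\R^q$ there is a sharp answer. If $\mu$ has a third moment, Yurinskii's bound on the Prokhorov distance \cite{Yur} says that $S_N$ and $W_N$ can be built on one probability space so that
\begin{equation}\label{abelian}
\PP(\|S_N-W_N\|>C)\le C N^{-1/2}.
\end{equation}
The Berry--Esseen theorem for convex sets follows at once. For lattice and spread-out laws, the theorems of Gnedenko and Prokhorov (see \cite{Pet}) also describe $S_N$ below the unit scale. The purpose of this paper is to prove all these statements on an arbitrary simply connected nilpotent Lie group.

\begin{example}[Heisenberg group]
Let $G=\R^3$ with $x*y=x+y+\frac12(0,0,x_1y_2-x_2y_1)$, and let $\mu$ be uniform on $\{0,(1,0,0),(0,1,0)\}$. This walk is biased. By Tutubalin's theorem \cite{Tut}, its recentered coordinates have sizes $N^{1/2},N^{1/2},N^{3/2}$ and become Gaussian after rescaling. Such a statement only sees sets that fill a positive fraction of a region of volume $N^{5/2}$. We shall see that the Gaussian description remains correct in $\ell^1$ on individual lattice points, with total error $O(N^{-1/2})$.
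\end{example}

For centered walks on general nilpotent groups, the central limit theorem (CLT) is due to Cr\'epel and Raugi \cite{CR}. On stratified groups, and still in the centered case, Pap \cite{Pap1} and Bentkus and Pap \cite{BP} gave Berry--Esseen estimates; see \cite{Pap2,Kun} for Lindeberg--Feller theorems and domains of attraction. Alexopoulos \cite{Ale1,Ale2} proved precise local estimates for centered walks with compact support that have a continuous density or live on a discrete group.

The CLT for biased walks was established by B\'enard and Breuillard \cite{BB1}, who found the correct rescaling. They assume a second moment. Under a third moment they obtain the rate $N^{-1/2}$ for test functions with $\dim G+4$ integrable derivatives. For indicator functions this gives only a smaller power of $N$, which deteriorates with the dimension. Local limit theorems were proved by Diaconis and Hough \cite{DH} for centered walks on the Heisenberg group, by Hough \cite{Hou} for centered non-lattice walks, and by B\'enard and Breuillard \cite{BB2} for biased non-lattice walks with moments of high order. The lattice case is listed as open in \cite{BB2}.

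Our main goal is the analogue of \eqref{abelian}, with the distance measured in the group \emph{before any rescaling}. The key point is that the law of $S_N$ has no structure between the unit scale and the macroscopic scale. In \cite{DH,Hou,BB2}, Fourier estimates of this kind come from permuting the increments. We use an energy argument instead. A function whose $L^2$ norm is not quickly dissipated by the walk must be almost invariant under many commutators, and an oscillating function cannot be. This argument loses no power of $N$ and needs no extra moment.

\subsection{Main results}

We identify $G$ with its Lie algebra $\kg$, of step $s$, through the exponential map. The symbol $*$ denotes both the group law and convolution, so that $x^{-1}=-x$. Throughout, the projection $\mu_{ab}$ of $\mu$ to $\kg/[\kg,\kg]$ has a finite mean and is not carried by an affine hyperplane.

We recall the rescaling of \cite{BB1}. If $X\in\kg$ lifts the mean of $\mu_{ab}$, the \emph{weight filtration} is
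\[
\kg^{(0)}=\kg^{(1)}=\kg,\qquad \kg^{(b+1)}=[\kg,\kg^{(b)}]+[X,\kg^{(b-1)}].
\]
It does not depend on the lift, and $[\kg^{(b)},\kg^{(b')}]\subseteq\kg^{(b+b')}$. Choose complements $\kg^{(b)}=\km^{(b)}\oplus\kg^{(b+1)}$ for $b\geq1$, and a Euclidean norm making them orthogonal. Take $X\in\km^{(1)}$, write $x=\sum_b x^{(b)}$, and set
\[
D_rx=\sum_b r^bx^{(b)},\qquad |x|=\max_b\|x^{(b)}\|^{1/b},\qquad \Theta_N(x)=D_{1/\sqrt N}\big(x*(-NX)\big).
\]
We define $d_\mu$ by $\det D_r=r^{d_\mu}$. The main theorem of \cite{BB1} states that if $\int|x|^2d\mu<\infty$, then $\Theta_N(S_N)$ converges in law to a measure $\nu$ with a Schwartz density. We shall work under the condition
\begin{equation}\tag{H}\label{H}
\int\|x^{(1)}\|^2d\mu<\infty,\qquad \lim_{t\to\infty}t^2\mu(|x|>t)=0,\qquad B:=\lim_{t\to\infty}\int_{|x|\le t}x^{(2)}d\mu\ \text{ exists.}
\end{equation}
It follows from $\int|x|^2d\mu<\infty$, and it is strictly weaker when $G$ is not abelian.

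A \emph{Brownian motion with bias $X$} is a left-invariant diffusion $(W_t)$ on $(G,*)$, started at $0$, with generator $\frac12\sum_{i=1}^qE_i^2+X+B$, where $(E_i)$ is a basis of $\km^{(1)}$ and $B\in\km^{(2)}$. It is \emph{associated with $\mu$} if $B$ is given by \eqref{H} and $x^{(1)}$ has identity covariance in the basis $(E_i)$. We write $\gamma_t$ for the law of $W_t$.

\begin{theorem}[CLT at bounded distance]\label{CLT}
The following are equivalent.
\begin{itemize}
\item[i)] $\Theta_N(S_N)$ converges in law to a probability measure $\nu$ with $\int|x|^2d\nu<\infty$.
\item[ii)] Condition \eqref{H} holds.
\item[iii)] There are a Brownian motion $W$ with bias $X$, a compact set $K\subseteq G$ and, for each $N$, a coupling of $S_N$ and $W_N$, such that $\PP(S_N\in W_N*K)\to1$.
\end{itemize}
In this case one may take for $W$ the Brownian motion associated with $\mu$, and $\nu$ is the limit law of \cite{BB1} with parameters $X,B,(E_i)$.
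\end{theorem}

In the remaining statements we assume \eqref{H}, and $W$ is associated with $\mu$. All the errors are measured by one quantity:
\begin{gather*}
\eps_t=\frac1{\sqrt t}\Big(1+\int_0^{\sqrt t}\omega(r)\,dr\Big),\\
\omega(r)=\sup_{t\ge r}\Big(t^2\mu(|x|>t)+\int_{|x|>t}\|x^{(1)}\|^2d\mu+\Big\|B-\int_{|x|\le t}x^{(2)}d\mu\Big\|\Big).
\end{gather*}
The function $\eps_t$ is continuous and decreases to $0$, the function $\sqrt t\,\eps_t$ is non-decreasing, and $\eps_t\ge\max(t^{-1/2},\omega(\sqrt t))$. If $\int|x|^2d\mu<\infty$, then $\omega(r)\le3\int_{|x|>r}|x|^2d\mu$, whence
\begin{equation}\label{epsbound}
\eps_N\le N^{-1/2}+3\int|x|^2\min\big(1,|x|/\sqrt N\big)\,d\mu .
\end{equation}
In particular $\eps_N\le 3m_3/\sqrt N$, where $m_3=\int(1+|x|)^3d\mu$. By the \emph{data} we mean $\kg$, its norm, the spaces $\km^{(b)}$ and the vectors $X,B,E_i$. The norm of a measure is its total variation. We call $\mu_{ab}$ \emph{non-lattice} if no coset of a proper closed subgroup carries it.

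\begin{theorem}[Rate of coupling]\label{coupling}\leavevmode
\begin{itemize}
\item[i)] There is $C$, depending only on the data, with the following property. If $r\ge1$ and $\eps_{r^2}\le1/C$, then for every $N\ge1$ there is a coupling with
\[
\PP\big(|W_N^{-1}*S_N|>Cr\big)\le C\eps_N .
\]
In particular one can achieve $\PP(|W_N^{-1}*S_N|>C'm_3)\le C'm_3/\sqrt N$, where $C'$ depends only on the data.
\item[ii)] If $\mu_{ab}$ is non-lattice, then for every neighborhood $U$ of $0$ there are couplings with $\PP(S_N\notin W_N*U)=O_{\mu,U}(\eps_N)$.
\item[iii)] If some convolution power of $\mu$ is not singular with respect to Haar measure, then $\|\mu^{*N}-\gamma_N\|+\|\Theta_N(\mu^{*N})-\nu\|=O_\mu(\eps_N)$.
\end{itemize}
\end{theorem}

\noindent\emph{Remark}. The hypotheses of ii) and iii) are clearly necessary for the errors to tend to $0$. The order $N^{-1/2}$ in i) cannot be improved, for any fixed radius, once a linear form on $\kg/[\kg,\kg]$ has a non-zero third cumulant. This follows from the one-term Edgeworth expansion on $\R$.

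\medskip

For $L\ge1$, let $\mathcal A_L$ be the class of Borel sets $A\subseteq\kg$ such that
\[
\vol\{x:\ \|x\|\le t,\ \dist(x,\partial A)\le\eta\}\le L\eta\,t^{\dim\kg-1}\qquad(t\ge1,\ \eta>0),
\]
for the Euclidean distance. It contains all convex sets for some $L=L(\dim\kg)$. By \cite{Won}, it contains all sublevel sets of polynomials of degree at most $k$ for some $L=L(\dim\kg,k)$.

\begin{theorem}[Berry--Esseen estimate for sets]\label{BE}
There is $C$, depending only on the data, such that for all $N\geq1$, all $A\in\mathcal A_L$ and all bounded Lipschitz functions $f$ on $\kg$,
\begin{align*}
|\PP(\Theta_N(S_N)\in A)-\nu(A)|&\le CL\,\eps_N,\\
|\E f(\Theta_N(S_N))-\nu(f)|&\le C\big(\|f\|_\infty+\mathrm{Lip}(f)\big)\eps_N .
\end{align*}
In particular $\Delta_N:=\sup_{A\text{ convex}}|\PP(\Theta_N(S_N)\in A)-\nu(A)|$ is $O(m_3/\sqrt N)$.
\end{theorem}

The moment conditions attached to the weight filtration are exactly the right ones. On $\R$, the next statement is due to Ibragimov \cite{Ibr}.

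\begin{theorem}[Characterization of the rate]\label{converse}
Let $0<\alpha<1$. Then $\Delta_N=O(N^{-\alpha/2})$ if and only if $\mu(|x|>t)=O(t^{-2-\alpha})$.
\end{theorem}

Finally, let $\Gamma$ be the smallest subgroup of $G$ that contains $x^{-1}*x'$ for all $x,x'\in\supp\mu$ and is normalized by $\supp\mu$. Then $S_N$ lies in the coset $\Gamma_N=(Nx_0)*\Gamma$, for any $x_0\in\supp\mu$. The image of $\Gamma$ spans $\kg/[\kg,\kg]$. So if $\Gamma$ is discrete, it is cocompact \cite[Chapter II]{Rag}, and we write $c_\Gamma$ for its covolume. Let $h_N$ be the density of $\gamma_N$.

\begin{theorem}[Local limit theorem on lattices]\label{LLT}
If $\Gamma$ is discrete, then
\[
\sum_{x\in\Gamma_N}\big|\PP(S_N=x)-c_\Gamma h_N(x)\big|+N^{d_\mu/2}\sup_{x\in\Gamma_N}\big|\PP(S_N=x)-c_\Gamma h_N(x)\big|=O_\mu(\eps_N).
\]
In particular $N^{d_\mu/2}\,\PP(S_N=x)=c_\Gamma\frac{d\nu}{dx}(\Theta_N(x))+O_\mu(\eps_N)$, uniformly in $x\in\Gamma_N$.
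\end{theorem}

\noindent\emph{Remark}. Our couplings concern one time $N$, and not whole trajectories. For non-lattice walks our estimates are of $L^1$ type, so they do not contain the local limit theorem of \cite{BB2}.

\subsection{Organization of the paper}

Section \ref{setup} lifts the walk to a free nilpotent group and truncates it. Section \ref{smooth} is the core of the paper: it shows that the walk becomes macroscopically smooth after one convolution at the unit scale. Section \ref{sec-coupling} constructs the coupling. Section \ref{global} proves Theorems \ref{CLT}, \ref{BE} and \ref{converse}. Section \ref{local} treats spread-out walks and walks on lattices.

\section{Set-up and notation}\label{setup}

Unless stated otherwise, \eqref{H} holds, and the constants in $\ll$ and $O(\cdot)$ depend only on the data and on the subscripts. We write $\br x=1+|x|$, and $\Sch$ denotes the Schwartz space.

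\subsection{Rescaled products}

By the bracket relations of the filtration, the expressions
\[
x*_\theta y=D_\theta(D_{1/\theta}x*D_{1/\theta}y),\qquad A_\theta=\theta^{-2}D_\theta\circ\ad X\circ D_{1/\theta}
\]
are polynomial in $\theta$. They therefore extend to $\theta\in[0,1]$. Rescaling into the unit ball gives
\begin{equation}\label{quasi}
\br{x*y}\ll\br x+\br y,\qquad \br{e^{t\ad X}y}\ll\sqrt{|t|}+\br y .
\end{equation}
For $\theta=N^{-1/2}$ we also have
\begin{equation}\label{theta}
\Theta_N(y'*x*y)=D_\theta y'*_\theta\Theta_N(x)*_\theta e^{A_\theta}D_\theta y .
\end{equation}
These two formulas do not use \eqref{H}.

\subsection{The free cover}

We combine the bias extension of \cite{BB1} with a lifting in the style of Rothschild and Stein \cite{RS}. Let $\kf$ be the free $s$-step nilpotent Lie algebra on $e_0,e_1,\dots,e_q$, also viewed as a group. It is graded by bracket length. It is also graded by weight, where $e_0$ has weight $2$ and the other generators have weight $1$. Fix a basis $(e_I)$ of iterated brackets of the generators and declare it orthonormal. The weight grading defines $x^{(b)}$, $D_r$ and $|x|$ on $\kf$. Here the $D_r$ are automorphisms, and all weights are at most $2s$.

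The $e_0$-coordinate $\tau:\kf\to\R$ is a homomorphism, which plays the role of time. Put $F_t=\tau^{-1}(t)$ and $\kn=F_0$. We identify $F_t$ with $\kn$ by subtracting $te_0$. Left and right translations permute these slices and preserve their Lebesgue measures. Let $\kn_a$ be the part of $\kn$ of length $a$, let $x_a$ be the corresponding component of $x\in\kn$, and put $\kn_{\ge a}=\bigoplus_{a'\ge a}\kn_{a'}$. The map $x\mapsto x_a$ is a homomorphism from $(\kn_{\ge a},*)$ to $(\kn_a,+)$.

Define a morphism $\pi:\kf\to\kg$ by $\pi(e_0)=X+B$ and $\pi(e_i)=E_i$. Let $\kn^{(b)}$ be the part of $\kn$ of weight at least $b$. Since right-normed brackets span $\kf$, these spaces satisfy the recursion defining $\kg^{(b)}$, with $\kn,e_0$ in place of $\kg,X$. As $\pi(\kn)=\kg$, we get $\pi(\kn^{(b)})=\kg^{(b)}$. Choose a linear section $\iota:\kg\to\kn$ of $\pi$ with $\iota(E_i)=e_i$ and $\iota(\km^{(b)})\subseteq\kn^{(b)}$, and set
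\[
\tilde x=e_0+\iota(x-X-B)\in F_1 .
\]
Then $\pi(\tilde x)=x$ and $|\tilde x|\ll\br x$. If $x$ has law $\mu$, then $\tilde x^{(1)}$ is centered with identity covariance. Moreover $\tilde x^{(2)}-e_0$ is a linear function of $x^{(2)}-B$. Let $\tilde\mu$ be the law of $\tilde x$.

Let $(\lambda_t)$ be the convolution semigroup on $\kf$ generated by $\frac12\sum_{i\ge1}e_i^2+e_0$. Then $\lambda_t=D_{\sqrt t}\lambda_1$ is carried by $F_t$, and $\pi(\lambda_t)=\gamma_t$. The coordinates of this diffusion are combinations of iterated Stratonovich integrals, so they have moments of all orders. Under $\lambda_1$, the component of weight $1$ is standard Gaussian and the component of weight $2$ has mean $e_0$.

\subsection{Truncation and replacement}

Put $\bar x=\tilde x$ if $|x|\le\sqrt N$, and $\bar x=e_0$ otherwise. Let $\kappa_N$ be the law of $D_{1/\sqrt N}\bar x$. It is carried by a subset of $F_{1/N}$ that is bounded uniformly in $N$, and
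\begin{equation}\label{trunc}
N\mu(|x|>\sqrt N)\le\eps_N .
\end{equation}
The next lemma is Lindeberg's argument, in a form close to \cite[Section 4]{BB1}.

\begin{lemma}[Replacement]\label{replace}
Let $\Phi$ be a $C^3$ map from $\kf$ to a Banach space, whose derivatives of orders $0$ to $3$ are bounded by $(1+\|y\|)^k$. Assume $\eps_N\le1$. Then
\begin{itemize}
\item[a)] $\|(\kappa_N-\lambda_{1/N})(\Phi)\|\ll_k\eps_N/N$;
\item[b)] $\int\|y\|^k\,d\kappa_N^{*n}\ll_k1$ for $0\le n\le N$;
\item[c)] $\|(\kappa_N^{*N}-\lambda_1)(\Phi)\|\ll_k\eps_N$.
\end{itemize}
\end{lemma}

\begin{proof}
a) By Taylor's formula, $\Phi(y)$ is a combination, with bounded coefficients, of monomials of weight at most $2$, plus a term $O_k(|y|^3\br y^{k'})$ for some $k'=k'(k,s)$. The integral of this last term is $O_k(N^{-3/2})$ for $\lambda_{1/N}$. For $\kappa_N$ it is
\[
\ll_k N^{-3/2}\Big(1+\int_0^{\sqrt N}t^2\mu(|x|>t)\,dt\Big)\le\eps_N/N .
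\]
On a monomial of degree $1$ or $2$ in $y^{(1)}$, the two measures differ by $O\big(\int_{|x|>\sqrt N}(1+\|x^{(1)}\|^2/N)\,d\mu\big)$. On a coordinate of $y^{(2)}$ they differ by $O\big(N^{-1}\|\int_{|x|\le\sqrt N}(x^{(2)}-B)\,d\mu\|\big)$. Both quantities are $O(\eps_N/N)$.

b) By a), $\kappa_N(P)=O_P(1/N)$ for each non-constant monomial $P$. The polynomials of weight at most $j$ form a finite-dimensional space that is invariant under translations. On this space the operator $P\mapsto\int P(\,\cdot*y)\,d\kappa_N(y)$ is thus $\mathrm{Id}+O_j(1/N)$. Its first $N$ powers are bounded, which gives the claim.

c) Use the identity
\begin{equation}\label{telescope}
\kappa_N^{*N}-\lambda_1=\sum_{j=0}^{N-1}\lambda_{j/N}*(\kappa_N-\lambda_{1/N})*\kappa_N^{*(N-1-j)},
\end{equation}
apply a) to $y\mapsto\Phi(x*y*x')$, and integrate over $x$ and $x'$ with the help of b).
\end{proof}

\section{Smoothness above the unit scale}\label{smooth}

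Let $C_0=2\dim\kf$. A constant $c_0\in(0,\frac12)$, depending only on the data, will be fixed in the proof of Lemma \ref{net}. Let $r_0>1$ satisfy $\eps_{r_0^2}=c_0$. We work at a scale $R$, in either of two regimes.
\begin{itemize}
\item[(G)] In the general regime, $R=4C_0r_0$ and $N\ge R^2$. Constants depend only on the data.
\item[(NL)] In the non-lattice regime, $\mu_{ab}$ is non-lattice, $R\in(0,1]$ is arbitrary, and $N$ is large in terms of $\mu$ and $R$. Constants may depend on $\mu$ and $R$.
\end{itemize}
Write $\kappa=\kappa_N$ and $\delta=R/\sqrt N$. By the monotonicity of $\eps_t$ and $\sqrt t\,\eps_t$, in both regimes
\begin{equation}\label{delta}
\eps_N\le c_0,\qquad \delta\le1,\qquad\delta\ll\eps_N .
\end{equation}
For the excluded values of $N$ we have $\eps_N\gg1$, so Theorems \ref{coupling} and \ref{BE} are trivial for them.

\subsection{Short commutator words}

The rescaled walk lives on the group $\Lambda=\tau^{-1}(\frac1N\Z)$. We first show that a length function which is small along the walk is small on a fine net in each $\kn_a$.

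\begin{lemma}[Nets]\label{net}
Let $\ell:\Lambda\to\R^+$ be continuous, with $\ell(0)=0$, $\ell(x^{-1})=\ell(x)$, $\ell(x*y)\le\ell(x)+\ell(y)$, and
\begin{equation}\label{length}
\int\ell^2\,d\kappa^{*m}\le m/N\qquad(1\le m\le N).
\end{equation}
Let $\delta\le\rho\le1$, and let $v\in\kn_a$ satisfy $|v|\le\rho$. Then there is $c\in\kn_{\ge a}$ with
\[
|v-c_a|\le\delta,\qquad |c|+\ell(c)\ll\rho .
\]
\end{lemma}

\begin{proof}
\underline{Generators at one scale}. Let $r_0^2\le m\le N$ and $t=\sqrt{m/N}$. Let $\eta>0$ be small in terms of $q$ and $s$. Put $\xi_0=0$, and $\xi_i=e_i$ for $1\le i\le q$. Fix functions $f_i\in C_c^\infty(\kf)$ with values in $[0,1]$, supported in $\{\|y^{(1)}-\xi_i\|\le\eta\}$, such that $\lambda_1(f_i)>0$.

The measures $D_{1/t}\kappa_N^{*m}$ and $\kappa_m^{*m}$ are the laws of two products that agree unless one of $m$ increments has $|x|>\sqrt m$. By \eqref{trunc} and Lemma \ref{replace} c),
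\[
(D_{1/t}\kappa^{*m})(f_i)\ge\lambda_1(f_i)-O(\eps_m)\ge\tfrac12\lambda_1(f_i),
\]
provided $c_0$ is small enough. This fixes $c_0$. By \eqref{length}, there are $y_i\in F_1\cap\supp f_i$ with $\ell(D_ty_i)\ll t$.

Put $g_0=y_0$, and $g_i=y_i*y_0^{-1}\in\kn$ for $i\ge1$. Then $g_i=e_i+O(\eta)$ modulo $[\kf,\kf]$. For a basis bracket $e_I\in\kn_a$, let $g_I$ be the group commutator of the same shape in the $g_i$. We have
\[
g_I\in\kn_{\ge a},\qquad (g_I)_a=e_I+O(\eta),\qquad |g_I|\ll1,\qquad \ell(D_tg_I)\ll t .
\]
For small $\eta$, the $(g_I)_a$ form an almost orthonormal basis of $\kn_a$. Given $v'\in\kn_a$ with $|v'|\le4C_0$, round its coordinates in this basis to integers. This yields a product $g$ of $O(1)$ elements $g_I^{\pm1}$ such that $|v'-g_a|\le C_0$.

\smallskip\noindent\underline{Descent through the scales}. Suppose $\rho\ge4C_0r_0/\sqrt N$. We can choose $m$ as above with $\rho/(4C_0)\le t\le\rho/(2C_0)$. Apply the first step to $v'=D_{1/t}v$ and set $c^1=D_tg$. Then
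\[
|v-c^1_a|\le\rho/2,\qquad |c^1|+\ell(c^1)\ll\rho .
\]
Repeat with $v-c_a^1$ and $\rho/2$, and continue until the radius falls below $4C_0r_0/\sqrt N$. The product $c=c^1*c^2*\cdots$ satisfies $|v-c_a|\le4C_0r_0/\sqrt N$ and $\ell(c)\ll\rho$. The element $D_{1/\rho}c^j$ has norm $O(2^{-j})$, hence length $O(2^{-j})$ for a left-invariant Riemannian metric. So $D_{1/\rho}c$ is bounded, that is, $|c|\ll\rho$. This settles the regime (G).

\smallskip\noindent\underline{The non-lattice case}. It remains to approximate any $v'\in\kn_a$ with $|v'|\le4C_0r_0$ by some $g\in\kn_{\ge a}$ satisfying $|v'-g_a|<R$, $|g|\ll1$ and $\ell(D_{1/\sqrt N}g)\ll N^{-1/2}$. Indeed $N^{-1/2}\ll\rho$, so we may then multiply $c$ by $D_{1/\sqrt N}g$.

As $\mu_{ab}$ is non-lattice, the group generated by $\supp\tilde\mu$ has dense image in $\Z e_0\oplus\kn_1\subseteq\kf/[\kf,\kf]$. Every basis bracket in $\kn_a$ involves a letter other than $e_0$. Hence the products of $a$-fold commutators of elements of this group have $\kn_a$-components dense in $\kn_a$. (For $a=1$, take the words with exponent sum zero.) By compactness, finitely many such words, in finitely many letters from $\supp\tilde\mu$, serve all the $v'$. They still do if each letter moves within a small ball. These balls have positive $\tilde\mu$-measure, and for large $N$ their elements are not truncated. By \eqref{length} with $m=1$, each contains a point $y\in F_1$ with $\ell(D_{1/\sqrt N}y)\ll N^{-1/2}$. We use these points as letters.
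\end{proof}

\subsection{Decay of oscillations}

Fix $\chi\in C_c^\infty(\kn)$ equal to $1$ near $0$. For $\zeta\in\kn^*$ put $f_\zeta=\chi\,e^{2\pi i\zeta}$, and let
\[
\mathcal Z_\delta=\{\zeta\in\kn^*:\ |\zeta(w)|\le\tfrac18\text{ whenever }|w|\le\delta\}.
\]
We write $U_yf(x)=f(y^{-1}*x)$. Thus $\kappa^{*n}*f_\zeta=\int U_yf_\zeta\,d\kappa^{*n}(y)$ is a function on $F_{n/N}$.

\begin{proposition}[Decay]\label{decay}
For $\zeta\in\mathcal Z_\delta$, $N/3\le n\le N$ and $A>0$,
\[
\|\kappa^{*n}*f_\zeta\|_2\ll_A(1+\|\zeta\|)^{-A}.
\]
\end{proposition}

\noindent{\bf Plan of the proof}. We assemble the functions $\kappa^{*k}*f_\zeta$ into one function on the space-time group $\Lambda$. Its displacement under translations is a length function, to which Lemma \ref{net} applies. The lemma provides a commutator for which our function is almost an eigenvector, with eigenvalue far from $1$. Bounding a displacement by an energy along words is familiar from pseudo-Poincar\'e inequalities \cite{VSC}, and commutators with the drift go back to H\"ormander \cite{Hor}.

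\begin{proof}
Fix an integer $J\ge1$. We may assume that $\|\zeta\|$ is large in terms of $J$.

\smallskip\noindent\underline{Choice of a level}. Let $M_a$ be the norm of the restriction of $\zeta$ to $\kn_{\ge a}$, so that $M_1=\|\zeta\|$ and $M_{s+1}=0$. Take the largest $a$ with $M_a\ge\|\zeta\|^{(4s)^{1-a}}$, and set $\rho=M_a^{-1/(2s)}$. Then $\rho$ is at most a fixed negative power of $\|\zeta\|$, and
\begin{equation}\label{gap}
M_{a+1}\le M_a^{1/(4s)}=\rho^{-1/2}.
\end{equation}
The restriction of $\zeta$ to $\kn_a$ has norm at least $M_a/2$. So there is $v\in\kn_a$ with $\zeta(v)=\frac12$ and $\|v\|\le\rho^{2s}$, hence $|v|\le\rho$. As $\zeta\in\mathcal Z_\delta$, this forces $\rho>\delta$. In particular $N$ is large in terms of $J$.

\smallskip\noindent\underline{A length function}. Put $f_k=\kappa^{*k}*f_\zeta$ and $I_k=\|f_k\|_2^2$. The sequence $(I_k)$ is non-increasing, and we may assume $I_n>0$. Let $p=\lfloor n/J\rfloor$ and $0\le k_0\le n-p$. Define $\bar f$ on $\Lambda$ to be $f_k$ on the slice $F_{k/N}$ for $k_0\le k<k_0+p$, and $0$ elsewhere. Equip $\Lambda$ with the Haar measure $\frac1N\sum_k\mathrm{Leb}_{F_{k/N}}$. The function $\kappa^{*m}*\bar f$ equals $f_k$ on $F_{k/N}$ for $k_0+m\le k<k_0+p+m$, and vanishes elsewhere. Therefore, in $L^2(\Lambda)$,
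\[
\int\|U_y\bar f-\bar f\|^2d\kappa^{*m}(y)=2\|\bar f\|^2-2\,\mathrm{Re}\langle\kappa^{*m}*\bar f,\bar f\rangle=\frac2N\sum_{j=0}^{\min(m,p)-1}I_{k_0+j}\le\frac{2m}NI_{k_0}.
\]
So Lemma \ref{net} applies to $\ell(y)=\|U_y\bar f-\bar f\|/\sqrt{2I_{k_0}}$. It gives $c\in\kn_{\ge a}$ with $|v-c_a|\le\delta$, $\|c\|\ll\rho$ and
\begin{equation}\label{invariant}
\|U_c\bar f-\bar f\|\ll\rho\sqrt{I_{k_0}} .
\end{equation}
By \eqref{gap}, $|\zeta(c)-\frac12|\le\frac18+O(\rho^{1/2})\le\frac14$. Hence $z=e^{-2\pi i\zeta(c)}$ satisfies $|1-z|\ge1$.

\smallskip\noindent\underline{An approximate eigenvector}. We claim that
\begin{equation}\label{eigen}
\|(U_c-z)^Jf_k\|_2\ll_J\rho^{J/4}\qquad(0\le k\le N).
\end{equation}
The left side is at most $\int\|(U_{c'}-z)^Jf_\zeta\|_2\,d\kappa^{*k}(y)$, where $c'=y^{-1}*c*y$. By Lemma \ref{replace} b), the points with $\|y\|>\rho^{-1/(4s)}$ contribute $O_J(\rho^J)$. For the other points, $\|c'\|\ll\rho^{3/4}$ and $c'-c\in\kn_{\ge a+1}$. The function $(U_{c'}-z)^Jf_\zeta$ is then supported in a fixed bounded set. Its value at $x$ is $z^J$ times the $J$-th forward difference at $t=0$ of
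\[
\psi(t)=e^{2\pi it\zeta(c)}f_\zeta\big((-tc')*x\big).
\]
By the Campbell--Hausdorff formula, $(-tc')*x=x-tc'+\sum_{j=1}^{s}t^jQ_j$, where $Q_j\in\kn_{\ge a+1}$ and $\|Q_j\|\ll\rho^{3j/4}$. The phase of $\psi$ is thus $2\pi$ times
\[
\zeta(x)-t\zeta(c'-c)+\sum_jt^j\zeta(Q_j).
\]
By \eqref{gap}, the coefficient of $t^j$ in this polynomial is $O(\rho^{3j/4-1/2})=O(\rho^{j/4})$ for $j\geq1$. The bound $O(\rho^{j/4})$ also holds for the argument of $\chi$. So $\psi^{(J)}=O_J(\rho^{J/4})$ on $[0,J]$, which proves \eqref{eigen}.

\smallskip\noindent\underline{Conclusion}. Since $U_c$ is unitary,
\[
\|\bar f\|\le\|(1-z)^J\bar f\|\le\|(U_c-z)^J\bar f\|+J2^{J-1}\|U_c\bar f-\bar f\| .
\]
On the other hand $\|\bar f\|^2\ge\frac pNI_{k_0+p}$. Together with \eqref{invariant} and \eqref{eigen}, this gives
\[
I_{k_0+p}\ll_J\rho^2I_{k_0}+\rho^{J/2}.
\]
Applying this for $k_0=0,p,\dots,(J-1)p$, we get $I_n\le I_{Jp}\ll_J\rho^{J/2}$. As $J$ is arbitrary, the proposition follows.
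\end{proof}

\subsection{Regularity of the walk and of the heat kernel}

Fix a Schwartz probability density $\phi$ on $\kn$, with $\phi(0)>0$, whose Euclidean Fourier transform is supported in $\mathcal Z_1$. One may take the square of a suitable band-limited function. Let $\phi_r$ be the density of the image of $\phi\,dx$ under $D_r$.

\begin{proposition}[Regularity]\label{regular}
For $N/3\le n\le N$, every Schwartz seminorm of $\kappa^{*n}*\phi_\delta$ is $O(1)$. Moreover $\lambda_1$ has a Schwartz density on $F_1$.
\end{proposition}

\begin{proof}
Translations and their inverses are polynomial maps. So for each Schwartz seminorm there are another one and an exponent $k$ such that $\|U_yg\|\ll(1+\|y\|)^k\|g\|'$. By Lemma \ref{replace} b), the operators $g\mapsto\kappa^{*n}*g$ are therefore equicontinuous on $\Sch$. In particular each seminorm of $g_\zeta=\kappa^{*n}*f_\zeta$ grows at most polynomially in $\zeta$.

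The topology of $\Sch$ is defined by the norms $\|H^jg\|_2$, where $H=-\Delta+\|x\|^2$, and $\|H^jg\|_2^2\le\|g\|_2\|H^{2j}g\|_2$. By Proposition \ref{decay}, each seminorm of $g_\zeta$ is thus $O_A((1+\|\zeta\|)^{-A})$ on $\mathcal Z_\delta$. Fourier inversion gives
\[
\kappa^{*n}*\phi_\delta=\kappa^{*n}*\big((1-\chi)\phi_\delta\big)+\int_{\mathcal Z_\delta}\widehat{\phi_\delta}(\zeta)\,g_\zeta\,d\zeta .
\]
Here $|\widehat{\phi_\delta}|\le1$, and $(1-\chi)\phi_\delta$ is bounded in $\Sch$ for $\delta\le1$. This proves the first assertion.

By Lemma \ref{replace} c), $\kappa_N^{*N}*\phi_\delta$ tends weakly to $\lambda_1$ as $N\to\infty$. The second assertion follows, since bounded subsets of $\Sch$ are relatively compact.
\end{proof}

The measure $\lambda_1$ depends only on $q$ and $s$. So the next lemma holds for every Brownian motion with bias $X$.

\begin{lemma}[Heat kernel]\label{heat}
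There is a $C^1$ curve $\theta\mapsto u_\theta$ from $[0,1]$ to $\Sch(\kg)$ such that $\Theta_N(W_N)$ has density $u_{1/\sqrt N}$. Moreover, for $M\ge0$ and $|y|,|y'|\le\sqrt N$,
\begin{equation}\label{osc}
|h_{N+M}(y'*x*y)-h_N(x)|\ll_M\frac{\br y+\br{y'}}{\sqrt N}\,H_N(x),
\end{equation}
where $H_N=N^{-d_\mu/2}(1+\|\Theta_N\|)^{-\dim\kg-1}$. Consequently, for all $y,y'\in G$,
\begin{equation}\label{tvshift}
\|\delta_{y'}*\gamma_N*\delta_y-\gamma_{N+M}\|\ll_M(\br y+\br{y'})/\sqrt N .
\end{equation}
\end{lemma}

\begin{proof}
Let $\theta=N^{-1/2}$. For $w\in F_1$ we have
\begin{equation}\label{ptheta}
p_\theta(w):=\Theta_N\big(\pi(D_{\sqrt N}w)\big)=\pi_\theta\big(w*(-e_0)\big)*_\theta b_\theta,
\end{equation}
where $\pi_\theta=D_\theta\pi D_{1/\theta}|_\kn$ and $b_\theta=D_\theta\big(N(X+B)*(-NX)\big)$. As $\pi(\kn^{(b)})=\kg^{(b)}$ for all $b$, the linear map $\pi_\theta$ is polynomial in $\theta$ and surjective, including at $\theta=0$. A bracket with $j$ entries from $\{X,B\}$, at least one of which is $B$, lies in $\kg^{(2j)}$. So $b_\theta$ is polynomial in $\theta$ as well.

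Let $u_\theta$ be the density of $p_\theta(\lambda_1)$. Locally in $\theta$, complete $\pi_\theta$ to a linear isomorphism. Then $u_\theta$ is obtained from a fixed Schwartz function by a linear change of variables, an integration over some coordinates, and a $*_\theta$-translation. All of these depend smoothly on $\theta$, which proves the first assertion.

Thus $h_N=N^{-d_\mu/2}u_\theta\circ\Theta_N$. By \eqref{quasi} and \eqref{theta},
\[
\Theta_{N+M}(y'*x*y)=D_{\sqrt{N/(N+M)}}\big(v'*_\theta\Theta_N(x)*_\theta v\big),
\]
where $v'=D_\theta y'$ and $v=e^{A_\theta}D_\theta(y*(-MX))$ have norm $O_M((\br y+\br{y'})/\sqrt N)$. The mean value theorem gives \eqref{osc}. Since $\int H_N\ll1$, we get \eqref{tvshift}, which is trivial when $|y|$ or $|y'|$ exceeds $\sqrt N$.
\end{proof}

Under \eqref{H} we set $\nu=u_0\,dx$; we check in Section \ref{sec-CLT} that this is the limit law of \cite{BB1}. By the lemma,
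\begin{equation}\label{nuclose}
\|\Theta_N(\gamma_N)-\nu\|\ll N^{-1/2}.
\end{equation}

\section{Coupling at bounded distance}\label{sec-coupling}

We remain in the regime (G) or (NL).

\subsection{Replacement in total variation}

\begin{proposition}\label{master}
We have $\|\tilde\mu^{*N}*\phi_R-\lambda_N\|\ll\eps_N$.
\end{proposition}

\begin{proof}
Let $g$ range over a bounded subset of $\Sch(F_t)$, with $0\le t\le1$. After identifying the slices with $\kn$, the maps $y\mapsto\delta_y*g$ and $y\mapsto g*\delta_y$ from $\kf$ to $L^1(\kn)$ are smooth, with polynomially bounded derivatives. By Lemma \ref{replace} a),
\[
\|(\kappa-\lambda_{1/N})*g\|+\|g*(\kappa-\lambda_{1/N})\|\ll\eps_N/N .
\]
Convolve \eqref{telescope} on the right with $\phi_\delta$. If $j\ge N/3$, take $g=\lambda_{j/N}$. Otherwise $N-1-j\ge N/3$, and we take $g=\kappa^{*(N-1-j)}*\phi_\delta$. Both choices are allowed by Proposition \ref{regular}. Summing over $j$ gives $\|(\kappa^{*N}-\lambda_1)*\phi_\delta\|\ll\eps_N$.

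Since $\lambda_1$ is Schwartz,
\begin{equation}\label{lamshift}
\|\lambda_1*\delta_y-\lambda_1\|\ll|y|\qquad(y\in\kn).
\end{equation}
Hence $\|\lambda_1*\phi_\delta-\lambda_1\|\ll\delta\ll\eps_N$. It remains to undo the truncation using \eqref{trunc}, and to apply $D_{\sqrt N}$.
\end{proof}

\subsection{Removing the smoothing}

The kernel $\phi$ cannot have compact support. Used directly, Proposition \ref{master} only gives couplings whose distances form a tight family. To obtain a bounded distance, we absorb the tails of $\phi$ in a collar around each test set. This is reminiscent of Laczkovich's argument for uniformly spread sets \cite{Lac}. Let $d$ be a left-invariant Riemannian distance on $(\kn,*)$, and let $V(r)$ be the volume of its balls. We need two classical results.

\begin{fact}[Volume growth \cite{Gui}]\label{growth}
There is an integer $k_1$ with $V(r)\asymp r^{k_1}$ for $r\ge1$.
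\end{fact}

\begin{fact}[Strassen \cite{Str}]\label{strassen}
Let $\alpha,\beta$ be probability measures on a complete separable metric space. If $\alpha(A)\le\beta(d(\cdot,A)\le L)+\eps$ for all closed sets $A$, then there is a coupling of $\alpha$ and $\beta$ under which the distance exceeds $L$ with probability at most $\eps$.
\end{fact}

\begin{lemma}[Smoothing inequality]\label{unsmooth}
There are $L$ and $C$, depending only on $\kn$, $d$ and $\phi$, with the following property. Let $\alpha,\beta$ be probability measures on $\kn$ such that $\|\alpha*\phi-\beta\|\le\eps$, and $\|\beta*\delta_y-\beta\|\le\eps$ whenever $d(0,y)\le1$. Then $\alpha$ and $\beta$ have a coupling under which the distance exceeds $2L$ with probability at most $C\eps$.
\end{lemma}

\begin{proof}
Let $L\ge2$ and $k=k_1+2$. The constants $C_1,C_2,C_3$ below do not depend on $L$. Let $A$ be closed and non-empty, and put $Z=\{d(\cdot,A)\ge2L\}$. By Fact \ref{strassen}, it suffices to prove $\alpha(A)\le\beta(Z^c)+C\eps$. We may assume $Z\neq\emptyset$. Set
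\[
t(x)=d(x,Z),\qquad f=\min\big(1,(t/L-1)_+\big),\qquad Y=\{0<t<L\},
\]
so that $f+\one_Y\le\one_{Z^c}$. Define $Pg(x)=\int g(x*y)\phi(y)\,dy$, and define $Q$ in the same way with the kernel
\[
\Psi(y)=V(L/2)^{-1}\big(1+d(0,y)/L\big)^{-k}.
\]
By Fact \ref{growth}, $\int\Psi\le C_1$ and $\int d(0,y)\Psi(y)\,dy<\infty$.

Let $x\in A$, so that $t(x)\ge2L$ and $f(x)=1$. The quantity $1-f(x*y)$ is at most $d(0,y)/L$, and it vanishes unless $d(0,y)>t(x)-2L$. Since $\phi$ has moments of all orders and $1+t(x)/L\le3(1+t(x)-2L)$, we get
\[
1-Pf(x)\le\frac{C_2}L\big(1+t(x)/L\big)^{-k}.
\]
A shortest path from $x$ to $Z$ contains a point where $t=L/2$. The open ball of radius $L/2$ about that point lies in $Y$, and within distance $t(x)$ of $x$. Hence $Q\one_Y\ge2^{-k}(1+t(x)/L)^{-k}$ on the unit ball about $x$. As $\phi(0)>0$, there is thus $C_3$ such that the function
\[
g=f+\frac{C_3}L\,Q\one_Y
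\]
satisfies $Pg\ge\one_A$. This function is bounded by $1+C_1C_3$. By subadditivity, $\|\beta*\delta_y-\beta\|\le(1+d(0,y))\eps$ for all $y$. So $\beta(Q\one_Y)\le C_1\beta(Y)+O_L(\eps)$, and
\[
\alpha(A)\le(\alpha*\phi)(g)\le\beta(g)+O(\eps)\le\beta(f)+\frac{C_1C_3}L\beta(Y)+O_L(\eps).
\]
We conclude by taking $L=\max(2,C_1C_3)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{coupling}, i) and ii)]
Take $\alpha=D_{1/R}(\delta_{-Ne_0}*\tilde\mu^{*N})$ and $\beta=D_{1/R}(\delta_{-Ne_0}*\lambda_N)$. By Proposition \ref{master}, \eqref{lamshift} and \eqref{delta}, Lemma \ref{unsmooth} applies with $\eps\ll\eps_N$. Dilate and translate back, then apply $\pi$. We obtain a coupling such that, outside an event of probability $O(\eps_N)$,
\begin{equation}\label{good}
S_N=W_N*\pi(D_Ry)\qquad\text{for some }y\in\kn\text{ with }d(0,y)\le2L .
\end{equation}
In the regime (G) we have $|\pi(D_Ry)|\ll R\ll r_0$, and $\eps_{r^2}\le c_0$ implies $r_0\le r$. This proves i); for the last sentence of i), take $r$ proportional to $m_3$. In the regime (NL), $\pi(D_Ry)\in U$ once $R$ is small enough, because $L$ does not depend on $R$. This proves ii).
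\end{proof}

\section{Global limit theorems}\label{global}

\subsection{The Berry--Esseen estimate}

\begin{proof}[Proof of Theorem \ref{BE}]
Work in the regime (G), and put $\xi=\Theta_N(W_N)$. On the event \eqref{good}, formulas \eqref{theta} and \eqref{delta} give
\[
\|\Theta_N(S_N)-\xi\|\le C\eps_N(1+\|\xi\|)^s .
\]
The density of $\xi$ is bounded in $\Sch$. With \eqref{nuclose}, this proves the estimate for Lipschitz functions.

Let $A\in\mathcal A_L$. On the same event, if exactly one of $\xi$ and $\Theta_N(S_N)$ lies in $A$, then $\dist(\xi,\partial A)\le C\eps_N(1+\|\xi\|)^s$. Split according to $j-1\le\|\xi\|<j$. For every $k$, this last event has probability
\[
\ll_k\sum_{j\ge1}j^{-k}\,L\eps_N\,j^{s+\dim\kg-1}.
\]
We take $k$ large and use \eqref{nuclose} again.
\end{proof}

\subsection{Necessity of the tail condition}\label{sec-CLT}

From now on constants may depend on $\mu$. The next lemma does not assume \eqref{H}.

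\begin{lemma}[One large jump]\label{jump}
Suppose that the laws of $\Theta_n(S_n)$ are tight. Then there is $C_4\ge1$ with the following property. For $1\le j\le N$ there is an event $\mathcal G_j$, of probability at least $0.9$ and depending only on $(X_i)_{i\ne j}$, on which
\[
|X_j|>C_4T\sqrt N\ \Longrightarrow\ |\Theta_N(S_N)|>2T\qquad(T\ge1).
\]
\end{lemma}

\begin{proof}
Write $S_{j-1}=y*(j-1)X$, $X_{j+1}*\dots*X_N=y'*(N-j)X$ and $S_N=z*NX$. Let $\mathcal G_j=\{|y|,|y'|\le C\sqrt N\}$, with $C$ given by tightness. We have
\[
X_j=e^{-(j-1)\ad X}(y^{-1}*z)*X*y'^{-1}.
\]
By \eqref{quasi}, on $\mathcal G_j$ the bound $|z|\le2T\sqrt N$ implies $|X_j|\ll T\sqrt N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{CLT}]
ii) $\Rightarrow$ iii). This follows from Theorem \ref{coupling} i).

iii) $\Rightarrow$ i). By \eqref{theta} and Lemma \ref{heat}, $\Theta_N(S_N)$ converges in law to $u_0\,dx$. This measure depends only on the data. The same data arise from a Gaussian law on $X+B+\km^{(1)}$, to which both our results and \cite[Theorem 1.1]{BB1} apply. So $u_0\,dx$ is the limit law of \cite{BB1}.

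i) $\Rightarrow$ ii). The sums $N^{-1/2}\sum_i(X_i^{(1)}-X)$ converge in law, so $\int\|x^{(1)}\|^2d\mu<\infty$ by the converse to the classical CLT.

Next let $p=\mu(|x|>C_4T\sqrt N)$ and $n=\min(N,\lfloor1/p\rfloor)$. Apply Bonferroni's inequality to the events $\mathcal G_j\cap\{|X_j|>C_4T\sqrt N\}$ for $j\le n$. It gives
\[
\PP(|\Theta_N(S_N)|>2T)\ge0.9\,np-\tfrac12(np)^2\ge\tfrac15\min(1,Np).
\]
For large $T$ we deduce $\limsup_{t\to\infty}t^2\mu(|x|>t)\le5C_4^2T^2\nu(|x|\ge2T)$. The right side tends to $0$ as $T\to\infty$, which is the second part of \eqref{H}.

Finally, $\kg/\kg^{(3)}$ has step at most $2$, and $X$ is central in it. Hence
\[
\Theta_N(S_N)^{(2)}=\frac1N\sum_iX_i^{(2)}+\frac1{2N}\sum_{i<j}[X_i^{(1)}-X,X_j^{(1)}-X]^{(2)}.
\]
Put $B_t=\int_{|x|\le t}x^{(2)}d\mu$. By the tail bound, $N\mu(|x|>\sqrt N)$ and $N^{-1}\int_{|x|\le\sqrt N}|x|^4d\mu$ tend to $0$. So the first term is $B_{\sqrt N}+o(1)$ in probability. The second term, say $Y_N$, is centered and bounded in $L^2$. Thus $B_{\sqrt N}+Y_N$ converges in law. This forces $B_{\sqrt N}$ to be bounded, and then to converge, by uniform integrability. For $N\le t^2\le N+1$ we have $\|B_t-B_{\sqrt N}\|\le(N+1)\mu(|x|>\sqrt N)\to0$. Hence $B_t$ converges.
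\end{proof}

\subsection{The converse to the Berry--Esseen estimate}

\begin{proof}[Proof of Theorem \ref{converse}]
For $0<\beta<1$, put $K_\beta=1+\sup_{t\ge1}t^{2+\beta}\mu(|x|>t)$. Integrating by parts in \eqref{epsbound} gives
\begin{equation}\label{Kbeta}
\eps_N\ll\frac{K_\beta}{\beta(1-\beta)}\,N^{-\beta/2}.
\end{equation}
So the tail condition is sufficient, by Theorem \ref{BE}. For the necessity, we first show that for all $k,T\ge1$ and all $N$ with $\eps_N\le0.4$,
\begin{equation}\label{lower}
N\mu(|x|>C_4T\sqrt N)\ll_k\Delta_N+N^{-1/2}+T^{-k}\eps_N .
\end{equation}

Let $\varphi$ be smooth and non-decreasing, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. With $p_\theta$ as in \eqref{ptheta}, define $f=\varphi(\|p_\theta\|/T)$ on $F_1$, and extend it to $\kf$ independently of the $e_0$-coordinate. The map $p_\theta$ is polynomial with bounded coefficients, and $f$ vanishes where $\|p_\theta\|\le T$. So the derivatives of $f$ of orders $0$ to $3$ are $O_k(T^{-k}(1+\|y\|)^{k'})$, for some $k'$.

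Let $Z$ and $\bar Z$ be the rescaled products of the $\tilde X_j$ and of their truncations $\bar X_j$. Then $p_\theta(Z)=\Theta_N(S_N)$, and $\bar Z$ has law $\kappa_N^{*N}$. The function $\varphi(\|\cdot\|/T)$ is an average of indicators of complements of balls. By \eqref{nuclose} and Lemma \ref{replace} c),
\[
|\E f(Z)-\lambda_1(f)|\le\Delta_N+O(N^{-1/2}),\qquad|\E f(\bar Z)-\lambda_1(f)|\ll_kT^{-k}\eps_N .
\]
Now $Z=\bar Z$ outside the event $\mathcal B=\bigcup_j\{|X_j|>\sqrt N\}$. Conditionally on $|X_j|>\sqrt N$, the variable $\bar Z$ has law $\kappa_N^{*(j-1)}*\delta_{e_0/N}*\kappa_N^{*(N-j)}$, whose moments are bounded. So $\E[f(\bar Z)\one_{\mathcal B}]\ll_kT^{-k}\eps_N$ by \eqref{trunc}. It follows that $\E[f(Z)\one_{\mathcal B}]$ is dominated by the right side of \eqref{lower}. On the other hand, the events
\[
\mathcal G_j\cap\{|X_j|>C_4T\sqrt N\}\cap\{|X_i|\le\sqrt N\text{ for all }i\ne j\}
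\]
are disjoint subsets of $\mathcal B$ on which $f(Z)=1$. Each has probability at least $\frac12\mu(|x|>C_4T\sqrt N)$. This proves \eqref{lower}.

Assume $\Delta_N=O(N^{-\alpha/2})$. Taking $T=N^\eta$ in \eqref{lower}, with $\eta$ small and $k$ large, shows that $K_\beta<\infty$ for all $\beta<\alpha$. Next let $\alpha/2\le\beta<\alpha$ and $t\ge1$. Use \eqref{Kbeta} and \eqref{lower} with $k=4$ and $N=\lfloor(t/C_4T)^2\rfloor$. We get
\[
t^{2+\beta}\mu(|x|>t)\le CT^3+CT^{-1}K_\beta ,
\]
where $C$ is independent of $\beta$, $t$ and $T$. If $N$ is too small for \eqref{lower}, then $t\ll T$ and this bound is trivial. Choosing $T=\max(1,2C)$ bounds $K_\beta$ uniformly in $\beta$. Letting $\beta\to\alpha$ gives $K_\alpha<\infty$.
\end{proof}

\section{Below the unit scale}\label{local}

Let $\psi=\pi(\phi_R\,dx)$, with $R$ as in (G). This is a probability measure on $G$ with moments of all orders, and Proposition \ref{master} gives
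\begin{equation}\label{masterG}
\|\mu^{*N}*\psi-\gamma_N\|\ll\eps_N .
\end{equation}
We show that a purely qualitative mixing property removes $\psi$ with no loss in the rate.

\begin{lemma}[Contraction]\label{contract}
Let $\psi'$ and $\eta_N$ be probability measures on $G$ such that
\begin{itemize}
\item[a)] $\|\mu^{*N}*\psi'-\eta_N\|\ll\eps_N$;
\item[b)] $\|\eta_N*\psi'-\eta_N\|+\|\eta_N*\mu^{*M}-\eta_{N+M}\|\ll_MN^{-1/2}$ for every $M$;
\item[c)] $\|\psi'*\mu^{*M}-\mu^{*M}\|\to0$ as $M\to\infty$.
\end{itemize}
Then $\|\mu^{*N}-\eta_N\|\ll\eps_N$.
\end{lemma}

\begin{proof}
The measures $\sigma_N=\mu^{*N}-\eta_N$ satisfy
\[
\sigma_{N+M}=\sigma_N*(\mu^{*M}-\psi'*\mu^{*M})+\sigma_N*\psi'*\mu^{*M}+(\eta_N*\mu^{*M}-\eta_{N+M}).
\]
For a fixed large $M$, this gives $\|\sigma_{N+M}\|\le\frac14\|\sigma_N\|+C\eps_N$. Since $\eps_N\le2\eps_{N+M}$ for $N\ge M$, the ratio $\|\sigma_N\|/\eps_N$ stays bounded.
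\end{proof}

Note that $\int\br y\,d\mu^{*M}<\infty$ for every $M$, by \eqref{H} and \eqref{quasi}.

\subsection{Spread-out walks}

\begin{proof}[Proof of Theorem \ref{coupling} iii)]
We apply Lemma \ref{contract} with $\psi'=\psi$ and $\eta_N=\gamma_N$. Conditions a) and b) follow from \eqref{masterG} and \eqref{tvshift}. By \eqref{tvshift}, condition c) follows once we know that $\|\mu^{*N}-\gamma_N\|\to0$.

The hypothesis makes $\mu_{ab}$ non-lattice. Translations act continuously on $L^1(G)$, so part ii) gives $\|(\mu^{*N}-\gamma_N)*f\|\to0$ for every $f\in L^1(G)$. Given $\eta>0$, choose $m$ such that the singular part of $\mu^{*m}$ has mass at most $\eta$. Then $\limsup_N\|(\mu^{*N}-\gamma_N)*\mu^{*m}\|\le2\eta$. With b), this yields $\limsup_N\|\mu^{*N}-\gamma_N\|\le2\eta$, as required.

The lemma now gives $\|\mu^{*N}-\gamma_N\|\ll\eps_N$, and \eqref{nuclose} completes the proof.
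\end{proof}

\subsection{Walks on lattices}

\begin{proof}[Proof of Theorem \ref{LLT}]
We may assume that $N$ is large. Let $\Omega$ be a bounded Borel set, of volume $c_\Gamma$, with $G=\bigsqcup_{x\in\Gamma}x*\Omega$. Then also $G=\bigsqcup_{x\in\Gamma_N}x*\Omega$, and $\Gamma_N*\Gamma_M=\Gamma_{N+M}$. Define probability measures on $\Gamma_N$ and on $\Gamma$ by
\[
\eta_N(x)=\gamma_N(x*\Omega),\qquad\psi'(x)=\psi(x*\Omega).
\]
Apply \eqref{osc} at the points $x*w$, for $w\in\Omega$, and integrate over $w$. This shows that $\eta_N-c_\Gamma h_N$ is $O(N^{-1/2})$ in $\ell^1(\Gamma_N)$ and $O(N^{-(d_\mu+1)/2})$ in $\ell^\infty(\Gamma_N)$.

\smallskip\noindent\underline{The $\ell^1$ estimate}. We check the conditions of Lemma \ref{contract}. Pushing \eqref{masterG} forward by $x*w\mapsto x$ gives a). For $y\in\Gamma_M$ with $M\ge0$, write $x*y*w=(x*w)*(w^{-1}*y*w)$. Then \eqref{osc} gives $\|\eta_N*\delta_y-\eta_{N+M}\|\ll_M\br y/\sqrt N$, and b) follows.

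For c) we use the standard entropy argument (see \cite{KV}). The measure $\mu^{*n}$ lives on a coset of the lattice $\Gamma$. By the Campbell--Hausdorff formula, $\|(-nx_0)*S_n\|\ll(n+\sum_i\|X_i\|)^s$, and $\|X_1\|$ has a finite moment of some positive order. Comparing with a law on $\Gamma$ proportional to $(1+\|x\|)^{-k}$, for $k$ large, gives the entropy bound $\mathsf H(\mu^{*n})=O(\log n)$. The increments
\[
\mathsf H(\mu^{*(n+1)})-\mathsf H(\mu^{*n})=\sum_g\mu(g)\,\mathrm{KL}\big(\delta_g*\mu^{*n}\,\big\|\,\mu^{*(n+1)}\big)
\]
are non-increasing, so they tend to $0$. By Pinsker's inequality, $\|\delta_g*\mu^{*n}-\mu^{*(n+1)}\|\to0$ for every $g\in\supp\mu$. Hence the subgroup
\[
\{g\in G:\ \|\delta_g*\mu^{*n}-\mu^{*n}\|\to0\}
\]
contains $x^{-1}*x'$ for all $x,x'\in\supp\mu$, and it is normalized by $\supp\mu$. It therefore contains $\Gamma$, and c) follows by dominated convergence. We conclude that $\sigma_N=\mu^{*N}-\eta_N$ satisfies $\|\sigma_N\|\ll\eps_N$.

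\smallskip\noindent\underline{The $\ell^\infty$ estimate}. Write $N=n+m$ with $n=\lfloor N/2\rfloor$. From $\mu^{*N}=\eta_n*\mu^{*m}+\sigma_n*\mu^{*m}$ we get
\[
\|\mu^{*N}\|_\infty\le CN^{-d_\mu/2}+\|\sigma_n\|\,\|\mu^{*m}\|_\infty .
\]
Since $\|\sigma_n\|\to0$, induction gives $\|\mu^{*N}\|_\infty\ll N^{-d_\mu/2}$. Therefore
\[
\|\mu^{*N}-\eta_n*\eta_m\|_\infty\le\|\sigma_n\|\,\|\mu^{*m}\|_\infty+\|\eta_n\|_\infty\|\sigma_m\|\ll\eps_NN^{-d_\mu/2}.
\]
Let $z\in\Gamma_N$, $x\in\Gamma_n$ and $w\in\Omega$. By \eqref{osc},
\[
\eta_m(x^{-1}*z)=c_\Gamma h_m\big((x*w)^{-1}*z\big)+O(N^{-(d_\mu+1)/2}).
\]
Multiply by $h_n(x*w)$, integrate over $w$ and sum over $x$. As $h_n*h_m=h_N$, we obtain $\eta_n*\eta_m(z)=c_\Gamma h_N(z)+O(N^{-(d_\mu+1)/2})$. This proves the $\ell^\infty$ estimate. The last assertion of the theorem follows from $\|u_\theta-u_0\|_\infty\ll\theta$.
\end{proof}

\end{document}
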